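\documentclass[12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\convol}{convol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Knotted spheres of large conformal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal volume of a $k$-dimensional submanifold of $\R^n$ is the supremum of $r^{-k}$ times its volume in a ball of radius $r$. Gromov and Guth proved that some knot types in $\R^3$ require arbitrarily large conformal length. We prove the same for knots of every dimension. For each $k\ge2$ we construct smooth $k$-spheres $K_q\subset\R^{k+2}$ such that the infimum of the conformal volume over the knot type of $K_q$ has order exactly $q$. These knot types also require arbitrarily large bi-Lipschitz distortion, filling distortion modulo two, and entropy. In codimension at least three, all knotted spheres have representatives of uniformly bounded conformal volume.
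\end{abstract}

\maketitle

\section{Introduction}

Two scale-invariant quantities are commonly used to measure how tangled a closed curve in $\R^3$ is. One is the distortion, the largest ratio of the distance along the curve to the distance in space. The other is the conformal length, which is bounded by a constant times the distortion. It is the case $k=1$ of the \emph{conformal volume} of a $k$-dimensional set $K\subset\R^n$,
$$\convol(K)=\sup_{a\in\R^n,\ r>0}\ r^{-k}\,\Vol_k\big(K\cap B(a,r)\big),$$
a variant of the invariant of Li and Yau \cite{LY}. Lower bounds for these quantities are delicate, because knotting can be spread over many places and many scales. For example, both remain bounded on suitable connected sums of any number of trefoils. Gromov \cite{G1} asked whether all knot types have representatives of uniformly bounded distortion, and Pardon \cite{P} showed that they do not. Gromov and Guth \cite{GG} proved that even the conformal length is unbounded. They used knots over which arithmetic hyperbolic $3$-manifolds are branched covers of degree three. Further results for classical knots are in \cite{BCTT} and \cite{V}.

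These papers leave open the same problem for $k\ge2$. Does every knotted $k$-sphere in $\R^n$ have a representative whose conformal volume is bounded in terms of $k$ and $n$ alone? To our knowledge, no unbounded sequence of knot types was known for any $k\ge2$. One cannot get such a sequence by spinning the classical examples, since thin tubes have almost no volume when $k\ge2$ (see Remark \ref{rem:ribbon}).

We answer the question for all $k\ge2$ and $n\ge k+2$. A uniform bound exists if $n\ge k+3$, and it does not exist if $n=k+2$. In Section 2 we construct, in every dimension, a knot of codimension two with a finite branched cover that maps to a torus with nonzero degree. Section 3 contains the upper bounds. In Section 4 we prove a criterion for a family of vector bundles on a sphere to be trivial. The main theorem is proved in Section 5: a satellite with winding number $q$ of any of the knots of Section 2 has conformal volume at least a constant times $q$, in any position, and this order is attained by cables. The reason is that the branched cover defines a nontrivial family of vector bundles on the sphere, whose curvature can be shared equally among the $q$ sheets of the satellite. As consequences, we obtain negative answers to two higher-dimensional versions of Gromov's question, one for bi-Lipschitz embeddings of the round sphere and one for filling volumes modulo two. We make no claim about the ratio of the inner and outer metrics of a knot when $k\ge2$.

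Several ideas are borrowed. Branched covers were first applied to conformal length in \cite{GG}. The family of flat line bundles on a torus was used by Lusztig \cite{L}. Obstructions coming from bundles of small curvature are the subject of Gromov's theory of $K$-area \cite{G2}. The extension of a flat bundle across a submanifold of codimension two is standard (see, e.g., \cite{KM}). The scale-invariant curvature bound in Section 4 is an $L^1$ version of the Morrey bounds used in gauge theory \cite{MR,TT,S}, and the averaging over balls there is analogous to that of Brezis and Nirenberg \cite{BN}.

\section{Examples of branched covers}

We write $S^n=\R^n\cup\{\infty\}$ and $T^n=\R^n/\Z^n$. A \emph{knot} is the image of a smooth embedding $S^k\to S^n$. It has codimension two unless we say otherwise. A \emph{Lipschitz knot} is the image of an injective Lipschitz map $S^k\to\R^n$. Two subsets of $\R^n$ are \emph{equivalent} if a homeomorphism of $\R^n$ takes one onto the other. In particular, smoothly isotopic knots in $\R^n$ are equivalent. The volume $\Vol_k$ is the Hausdorff measure.

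The exterior $X$ of a knot $J\subset S^n$ is the complement of an open tubular neighborhood of $J$. Let $\widehat X\to X$ be a finite connected covering. The boundary of $\widehat X$ is fibered by the circles that cover the meridians of $J$. Filling in these circles with discs gives a closed oriented $n$-manifold $M$, a \emph{branched cover} of $J$. We call $J$ \emph{toral} if some branched cover of $J$ admits a map of nonzero degree to $T^n$.

\medskip
\noindent{\bf Example 1.} By a theorem of Hilden, Lozano and Montesinos \cite{HLM}, every closed connected orientable $3$-manifold is a branched cover of the figure-eight knot. This applies to $T^3$, so the figure-eight knot is toral.

\medskip
\noindent{\bf Example 2.} Let $n\ge3$, and let $P\subset S^{n+1}$ be obtained from the trefoil by repeated spinning \cite{A}. Spinning preserves the knot group and the meridians. Thus the group of $P$ is $G=\langle a,b\mid aba=bab\rangle$, where $a$ and $b$ are meridians. Put $\zeta=\exp(i\pi/3)$. Since $\zeta^2+1=\zeta$, the formulas
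$$a(w)=\zeta w,\qquad b(w)=\zeta w+1$$
define an action of $G$ on $\C$ by the maps $w\mapsto\zeta^jw+u$, with $u\in\Z[\zeta]$. Let $\eta$ be a smooth embedded loop in the exterior of $P$ representing $ba^{-1}$. This element acts as the translation by $1$.

For an integer $e\ge1$, let $H\subset G$ consist of the elements that act as translations by vectors of $e\Z[\zeta]$. It is a normal subgroup of finite index, and $\eta$ has order $e$ in $G/H$. Let $Z$ be the corresponding branched cover of $P$. The preimage of $\eta$ in $Z$ consists of loops $\eta_1,\dots,\eta_l$, each covering $\eta$ with degree $e$. We number them so that $\eta_1$ represents $(ba^{-1})^e\in H$.

Define a homomorphism $z:H\to\Z$ by sending an element that translates by $e(u_1+u_2\zeta)$ to $u_1$. A power of a meridian has a fixed point in $\C$, so it acts trivially whenever it belongs to $H$. Hence $z$ defines a class
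$$z\in H^1(Z;\Z)\qquad\mbox{with}\qquad z(\eta_1)=1.$$

\medskip
\noindent{\bf Example 3.} Let $J\subset S^n$ be a knot, $n\ge3$, and let $J'\subset S^{n+1}$ be its $e$-twist spin, $e\ge1$. Denote by $\Sigma$ the $e$-fold cyclic branched cover of $J$, and by $\Sigma^\circ$ the complement of an open ball in $\Sigma$. Zeeman's theorem \cite{Z} states that $J'$ is a knot whose exterior $X'$ is a bundle over $S^1$ with fiber $\Sigma^\circ$ and structure group $\Z/e$. In particular,
\begin{equation}\label{eq:zeeman}
\Sigma^\circ\times S^1\ \mbox{ is an $e$-fold cover of }\ X'.
\end{equation}

Since $n+1\ge4$, the loop $\eta$ of Example 2 is unknotted in $S^{n+1}$. The complement of an open tubular neighborhood of $\eta$ is therefore a copy of $S^{n-1}\times D^2$ containing $P$. Identify it with a closed tubular neighborhood of $J'$. Then $P$ becomes a knot in $S^{n+1}$, which we denote by $J^{(e)}$. The exterior of $J^{(e)}$ is obtained from the exterior of $P$ by removing a tubular neighborhood of $\eta$ and attaching $X'$ in its place. The two pieces meet along $S^{n-1}\times S^1$. The fundamental group of this manifold is infinite cyclic. Its generator is parallel to $\eta$ on one side, and it is a meridian of $J'$ on the other.

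\begin{theorem}\label{thm:toral}
If $J\subset S^n$ is toral and $n\ge3$, then $J^{(e)}\subset S^{n+1}$ is toral for some $e$. Consequently, there are toral knots in $S^n$ for every $n\ge3$.
\end{theorem}

\begin{proof}
Let $f:M\to T^n$ be a map of nonzero degree from a branched cover of $J$. A further finite covering of the exterior extends to a map of branched covers of positive degree. So we may assume that the covering is regular. Let $e$ be the order of a meridian in its deck group. Intersect the subgroup defining the covering with the kernel of the linking number modulo $e$. The covering remains regular, the meridians still have order $e$, and the covering now factors through the $e$-fold cyclic one. The resulting map $M\to\Sigma$ is an unbranched covering, of some degree $m$.

The preimage $M^\circ$ of $\Sigma^\circ$ is the complement of $m$ open balls in $M$. After a homotopy, $f$ is smooth and equals $0$ near the closures of these balls. By (\ref{eq:zeeman}), the manifold $Y=M^\circ\times S^1$ is a finite cover of $X'$. It has $m$ boundary components, each covering $\partial X'$ with degree $e$. Let $t\in H^1(Y;\Z)$ be the class of the projection to $S^1$. With a suitable choice of sign, $t$ equals $1$ on every loop of $\partial Y$ that covers the meridian $e$ times.

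Let $Z^\circ$ be the complement in $Z$ of the lifted open tubular neighborhoods of $\eta_1,\dots,\eta_l$. Take copies $Y_1,\dots,Y_l$ of $Y$ and copies $Z^\circ_1,\dots,Z^\circ_m$ of $Z^\circ$. For all $i$ and $j$, glue the $i$-th boundary component of $Y_j$ to the $j$-th boundary component of $Z^\circ_i$. Both are connected $e$-fold covers of $S^{n-1}\times S^1$, so we can glue them by an isomorphism of coverings. The result is a branched cover $M'$ of $J^{(e)}$.

The classes $z$ on the pieces $Z^\circ_i$ and $z(\eta_j)\,t$ on the pieces $Y_j$ agree on all common boundary components. By the Mayer--Vietoris sequence, they are the restrictions of a class in $H^1(M';\Z)$. Represent this class by a map $g:M'\to S^1$. Define $f':M'\to T^n$ by $f'(x,\theta)=f(x)$ on $Y_1$, and by $f'=0$ elsewhere. The preimage of a nonzero regular value of $f'$ consists of circles $\{x\}\times S^1\subset Y_1$, and their algebraic number is $\pm\deg f$. On each of them, $g$ has degree $z(\eta_1)=1$. Thus $(f',g):M'\to T^{n+1}$ has degree $\pm\deg f\ne0$.

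The last assertion follows by induction from Example 1.
\end{proof}

\section{Examples with controlled conformal volume}

We use three elementary properties of $\convol$. It is invariant under similarities and subadditive under unions. It is finite for compact smooth submanifolds, possibly with boundary. It changes by a bounded factor under a fixed bi-Lipschitz map.

\medskip
\noindent{\bf Example 4.} Give the two planes $\R^k\times\{(\pm\frac12,0)\}\subset\R^k\times\R^2$ the orientation of $\R^k$. Join them by a thin tube around the segment from $(0,(-\frac12,0))$ to $(0,(\frac12,0))$. The space of $k$-frames in the $(k+1)$-dimensional normal space of this segment is connected, so the tube can be chosen compatible with the orientations. We obtain a smooth oriented manifold $W$, which differs from the two planes only in a compact subset of the open unit ball.

Let $J\subset\R^{k+2}$ be a knot, and let $\iota:S^k\times D^2\to\R^{k+2}$ be a tubular neighborhood of $J$. Fix a metric on $S^k$ containing a flat ball of radius $2$, with center $0$ and first coordinate vector $e_1$. For an integer $q\ge1$, put $h=1/(2q)$ and consider the $q$ spheres $S^k\times\{(jh,0)\}$, $1\le j\le q$. The open balls of radius $h$ centered at the points
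$$\big((-1)^jh\,e_1,\ ((j+\tfrac12)h,0)\big),\qquad 1\le j\le q-1,$$
are disjoint, and the $j$-th ball meets only the spheres with indices $j$ and $j+1$. In each ball, replace the two discs by the corresponding part of a copy of $W$ scaled by $h$. This gives a connected sum of the $q$ spheres. Its image under $\iota$ is a knot, which we call the \emph{$q$-cable} of $J$.

The $q$-cable is homologous to $q[J]$ in the open tubular neighborhood. It is covered by the images of $q$ parallel spheres and of $q-1$ similar copies of a fixed compact part of $W$. Hence its conformal volume is at most $Cq$, where $C$ does not depend on $q$.

\medskip
\noindent{\bf Example 5.} Let $n>k$, and fix finitely many knots $S^k\subset\R^n$. Represent each of them by an embedded copy of $\R^k$ that is standard outside a compact subset of the open unit ball. Fix also an unknotted sphere containing a flat $k$-disc. Any connected sum of copies of the given knots is obtained by inserting scaled copies of these models in disjoint balls, of the same small radius $\rho$, centered on the flat disc.

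A ball of radius $r\le\rho$ meets at most $3^k$ of the inserted pieces, and each of them contributes at most $Cr^k$ to the volume in this ball. A ball of radius $r\ge\rho$ meets at most $(3r/\rho)^k$ pieces, each of volume at most $C\rho^k$. Thus all these connected sums have uniformly bounded conformal volume.

\begin{theorem}\label{thm:codim3}
If $n\ge k+3$, then every knot $S^k\subset\R^n$ is smoothly isotopic to a knot of conformal volume at most $C(k,n)$.
\end{theorem}

\begin{proof}
By Haefliger \cite{H}, for $n\ge k+3$ the isotopy classes of smooth embeddings $S^k\to S^n$ form a finitely generated abelian group under connected sum. By general position, these are also the isotopy classes in $\R^n$. Apply Example 5 to a finite set of generators and their inverses.
\end{proof}

\begin{remark}\label{rem:ribbon}
For $k\ge2$ there is also a uniform bound for ribbon knots, and so for all spun classical knots. Such a knot is made from unit spheres, which can be placed far apart, by attaching tubes along disjoint arcs. Fix the arcs and let the radius of the tubes tend to zero. Their total volume tends to zero, so they are negligible in balls larger than any fixed size. A small enough ball meets at most one sphere and one nearly straight tube. This remark is not used below.
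\end{remark}

\section{Bundles with small curvature}

If $F$ is the curvature of a unitary connection over $\R^n$, we denote by $|F|$ the maximum of the operator norm of $F(u,v)$ over orthonormal pairs of vectors $u,v$. Let $v_n$ be the volume of the unit ball of $\R^n$, and put
$$\varepsilon_n=\frac{v_n}{16\cdot3^n}.$$

\begin{theorem}\label{thm:bundle}
Let $n\ge2$, let $T$ be a closed connected manifold, and let $E\to S^n\times T$ be a Hermitian vector bundle with a unitary connection. Denote by $F_s$ the curvature of its restriction to $S^n\times\{s\}$. Suppose that all $F_s$ vanish outside a fixed ball of $\R^n$. Suppose also that, for some $\varepsilon<\varepsilon_n$,
\begin{equation}\label{eq:morrey}
\int_{B(a,r)}|F_s|\le\varepsilon\,r^{n-2}\qquad\mbox{for all }\ a\in\R^n,\ r>0,\ s\in T.
\end{equation}
Then $E$ is isomorphic to the pullback of a bundle on $T$.
\end{theorem}

\begin{proof}
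The one-point compactification of the half-space $\R^n\times[0,\infty)$ is a closed ball $D^{n+1}$ with boundary $S^n$. Since this ball is contractible, it suffices to extend $E$ to $D^{n+1}\times T$. The fiber over $(a,r,s)$ will be a space of almost parallel sections over $B(a,r)\times\{s\}$.

Let $d$ be the rank of $E$. Near $\infty$, parallel transport in $S^n\times\{s\}$ does not depend on the path, and it identifies $E_{x,s}$ with $E_{\infty,s}$. Using this identification and a partition of unity, embed $E$ isometrically in a trivial bundle with fiber $\C^N$ so that the following holds for some ball $B_0\subset\R^n$. For $x\notin B_0$ the subspace $E_{x,s}$ equals $E_{\infty,s}$, and parallel transport along any path in $(S^n\setminus B_0)\times\{s\}$ is the identity.

For $x,y\in\R^n$, let $\tau_s(x,y):\C^N\to\C^N$ be the orthogonal projection onto $E_{y,s}$ followed by parallel transport along the segment from $y$ to $x$. Then $\tau_s(y,x)=\tau_s(x,y)^*$. Let $\mathcal H$ be the space of $L^2$ functions from the unit ball to $\C^N$, for the Lebesgue measure normalized to have total mass one. For $a\in\R^n$ and $r\ge0$, let $A_{a,r,s}$ be the integral operator on $\mathcal H$ with kernel $\tau_s(a+rx,a+ry)$. By the Cauchy--Schwarz inequality, an operator with kernel $\kappa$ has norm at most
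\begin{equation}\label{eq:kernel}
\Big(\iint\|\kappa(x,y)\|^2\,dx\,dy\Big)^{1/2},
\end{equation}
where $\|\cdot\|$ is the operator norm on $\C^N$. So $A_{a,r,s}$ is a norm-continuous family of self-adjoint operators. For $r=0$, the operator $A_{a,0,s}$ is the orthogonal projection onto the constant functions with values in $E_{a,s}$.

Let $A_{\infty,s}$ be the orthogonal projection onto the constant functions with values in $E_{\infty,s}$. We claim that this extends the family continuously to $D^{n+1}\times T$. We have $\tau_s(x,y)$ equal to the projection onto $E_{\infty,s}$ unless the segment $[x,y]$ meets $B_0$. By (\ref{eq:kernel}), it is enough to show that the proportion of pairs $x,y\in B(a,r)$ for which $[x,y]$ meets $B_0$ tends to zero as $(a,r)\to\infty$. If $r$ is bounded and $|a|\to\infty$, then $B(a,r)$ eventually misses $B_0$. If $r\to\infty$, rescale $B(a,r)$ to the unit ball. Then $B_0$ becomes a ball of radius $\sigma\to0$. The points $x$ within distance $\sqrt\sigma$ of its center have measure tending to zero. For every other $x$, the point $y$ must lie in a cone with vertex $x$ and angle $O(\sqrt\sigma)$. These estimates are uniform in $a$, and the claim follows.

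Now fix $s$ and a ball $B=B(a,r)$ with $r>0$. Identify $B$ with the unit ball, and write $A=A_{a,r,s}$ and $\tau=\tau_s$. For $z\in B$, the map $v\mapsto\tau(\,\cdot\,,z)v$ is an isometric embedding of $E_{z,s}$ in $\mathcal H$. The orthogonal projection $\Pi_z$ onto its image has rank $d$ and kernel $\tau(x,z)\tau(z,y)$. Let $\Phi(x,y,z)$ be the integral of $|F_s|$ over the flat triangle with vertices $x,y,z$. The holonomy of a unitary connection around a disc differs from the identity by at most the integral of the norm of the curvature over the disc. Therefore
$$\|\tau(x,y)-\tau(x,z)\tau(z,y)\|^2\le\min\{2,\Phi(x,y,z)\}^2\le2\,\Phi(x,y,z).$$

We estimate the mean of $\Phi$ over $B\times B\times B$. Each triangle has area at most $2r^2$. So $\Phi(x,y,z)$ is at most $2r^2$ times the mean of $|F_s|(\lambda_1x+\lambda_2y+\lambda_3z)$ over the barycentric coordinates $\lambda$. Fix $\lambda$. One of its coordinates, say $\lambda_1$, is at least $1/3$. For fixed $y$ and $z$, the map $x\mapsto\lambda_1x+\lambda_2y+\lambda_3z$ takes $B$ into $B$ and has Jacobian at least $3^{-n}$. By (\ref{eq:morrey}), the mean of $\Phi$ is at most
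$$2r^2\cdot\frac{3^n}{v_nr^n}\int_B|F_s|\ \le\ \frac{2\cdot3^n\varepsilon}{v_n}\ <\ \frac18 .$$
By (\ref{eq:kernel}), the mean of $\|A-\Pi_z\|^2$ over $z\in B$ is less than $1/4$. Hence $\|A-\Pi_z\|<1/2$ for some $z$. No operator on the segment from $\Pi_z$ to $A$ has $1/2$ in its spectrum. It follows that the spectral subspace of $A$ for the interval $(1/2,\infty)$ has dimension $d$.

We have shown that $1/2$ is outside the spectrum of every operator of our family over $D^{n+1}\times T$. The spectral projections for $(1/2,\infty)$ therefore vary continuously. Their images form a vector bundle of rank $d$ on $D^{n+1}\times T$, and its restriction to $S^n\times T$ is $E$.
\end{proof}

\section{Main result}

For a knot $K\subset\R^n$ of dimension $k$, define the \emph{filling distortion modulo two} by
$$\delta(K)=\sup_\Omega\ \frac{\min\{\Vol_k\Omega,\ \Vol_k(K\setminus\Omega)\}}{\Fill(\partial\Omega)}.$$
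Here $\Omega$ runs over the open subsets of $K$ with smooth nonempty boundary, and $\Fill(\partial\Omega)$ is the infimum of the masses of the $k$-chains modulo two in $\R^n$ with boundary $\partial\Omega$. Clearly $\delta(K)\ge1$. For $k=1$ this is the usual distortion of a closed curve.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $n=k+2$. There exist knots $K_q\subset\R^n$, $q=1,2,\dots$, and constants $c,C>0$ depending only on $k$, such that

\smallskip
$1)$\ $\convol(K_q)\le Cq$;

\smallskip
$2)$\ every Lipschitz knot $K$ equivalent to $K_q$ satisfies
$$\convol(K)\ \ge\ \frac{\varepsilon_n}{\pi}\,q\ =\ \frac{v_n}{16\pi\,3^n}\,q;$$

$3)$\ every bi-Lipschitz embedding $\varphi$ of the round sphere $S^k$ in $\R^n$ whose image is equivalent to $K_q$ satisfies $\Lip(\varphi)\Lip(\varphi^{-1})\ge c\,q^{1/k}$;

\smallskip
$4)$\ every knot $K$ equivalent to $K_q$ satisfies $\delta(K)\ge c\,q^{1/3}$.
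\end{theorem}

By Theorem \ref{thm:toral}, there is a toral knot $J_0\subset\R^n$. Let $K_q$ be its $q$-cable. Statement 1 was proved in Example 4.

Let $U_0$ be the open tubular neighborhood of $J_0$ used in that example. Let $\Psi$ be any homeomorphism of $\R^n$, extended to $S^n$, and put $J=\Psi(J_0)$ and $U=\Psi(U_0)$. The set $U$ is open and bounded. In Steps 1--3 we prove the following assertion, which contains statement 2:
\begin{equation}\label{eq:satellite}
\begin{array}{c}
\mbox{if a Lipschitz knot $K\subset U$ is homologous to $q[J]$ in $U$, $q\ge1$,}\\[2pt]
\mbox{then }\ \convol(K)\ge\varepsilon_n\,q/\pi .
\end{array}
\end{equation}

\medskip
\noindent{\bf Step 1.} We construct a vector bundle on $S^n\times T^n$.

Take a branched cover of $J_0$ with a map of nonzero degree to $T^n$. Since $k\ge2$, the preimage of a closed tubular neighborhood of $J_0$ is a disjoint union of simply connected pieces. After a homotopy, the map equals $0$ on the preimage of a neighborhood of $\overline{U_0}$. Transport the covering by $\Psi$, give it the smooth structure lifted from $S^n\setminus J$, and approximate the map by a smooth one. We obtain a smooth covering $p:M\to S^n\setminus J$ of finite degree $d$ and a smooth map $f:M\to T^n$ such that
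\begin{equation}\label{eq:degree}
f=0\ \mbox{ on }\ p^{-1}(U\setminus J),\qquad \int_Mf^*(dx_1\wedge\dots\wedge dx_n)\ne0 .
\end{equation}
Indeed, $f$ is constant outside a compact set, and up to sign the integral is the degree of the original map.

Let $(x,s)$ be the coordinates on $T^n\times T^n$. The form $\sum_jdx_j\wedge ds_j$ has integer periods. So there is a Hermitian line bundle $L$ on $T^n\times T^n$ with a unitary connection of curvature $2\pi i\sum_jdx_j\wedge ds_j$. Its restriction to $\{0\}\times T^n$ is flat. After tensoring $L$ with a flat bundle pulled back from the second factor, we may assume that this restriction is trivial, with the trivial connection. Consider the direct image
$$E^\circ=(p\times\mathrm{id})_*(f\times\mathrm{id})^*L .$$
It is a Hermitian bundle of rank $d$ on $(S^n\setminus J)\times T^n$. Its unitary connection $\nabla^\circ$ is flat on each slice $(S^n\setminus J)\times\{s\}$.

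By (\ref{eq:degree}), over $(U\setminus J)\times T^n$ the bundle $E^\circ$ is the pullback of a flat unitary bundle on $U\setminus J$. The group $\pi_1(U\setminus J)$ is infinite cyclic, so this flat bundle is a sum of flat line bundles. Write their holonomies around the meridian as $e^{i\lambda_1},\dots,e^{i\lambda_d}$, with $|\lambda_j|\le\pi$. Let $\Lambda$ be the constant diagonal matrix with entries $\lambda_j$, and let $\alpha$ be a smooth closed real $1$-form on $U\setminus J$ with period $1$ on the meridian. Then $E^\circ$ has a unitary trivialization over $(U\setminus J)\times T^n$ in which
$$\nabla^\circ=d-i\Lambda\alpha .$$
Use this trivialization to extend $E^\circ$ across $J\times T^n$. We obtain a Hermitian bundle $E$ on $S^n\times T^n$, trivialized over $U\times T^n$.

Call a smooth real $1$-form $\gamma$ on $U$ \emph{admissible} if it equals $\alpha$ outside a compact subset of $U$ containing $J$. An admissible form defines a unitary connection $\nabla^\gamma$ on $E$, equal to $d-i\Lambda\gamma$ over $U\times T^n$ and to $\nabla^\circ$ elsewhere. On every slice $S^n\times\{s\}$ its curvature is
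\begin{equation}\label{eq:slice}
F_s=-i\Lambda\,d\gamma\ \mbox{ on }U,\qquad F_s=0\ \mbox{ outside }U .
\end{equation}

\medskip
\noindent{\bf Step 2.} The bundle $E$ is not the pullback of a bundle on $T^n$.

Let $\chi$ be a smooth function with compact support in $U$, equal to $1$ near $J$. The form $\gamma_0=(1-\chi)\alpha$ is admissible. Let $F$ be the full curvature of $\nabla^{\gamma_0}$ on $S^n\times T^n$. Over $U\times T^n$ it does not involve the differentials $ds_j$, so the $2n$-form $\tr F^n$ vanishes there. Elsewhere $F$ is the curvature of the direct image. By (\ref{eq:degree}),
\begin{align*}
\int_{S^n\times T^n}\tr F^n&=\int_{M\times T^n}\Big(2\pi i\sum_jf^*dx_j\wedge ds_j\Big)^n\\
&=\pm\,n!\,(2\pi i)^n\int_Mf^*(dx_1\wedge\dots\wedge dx_n)\ \ne\ 0 .
\end{align*}
Thus the Chern character of $E$ has a nonzero component of degree $2n$. This is impossible for a bundle pulled back from a manifold of dimension $n$.

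\medskip
\noindent{\bf Step 3.} We spread the curvature along $K$ and prove (\ref{eq:satellite}).

The pair $(U,J)$ is homeomorphic to $(S^k\times\R^2,\ S^k\times\{0\})$. Hence both maps
$$H^1(U\setminus J;\Z)\longrightarrow H^2(U,U\setminus J;\Z)\longrightarrow H^2_c(U;\Z)$$
are isomorphisms of infinite cyclic groups. Up to sign, the image of $[\alpha]$ is represented by the compactly supported form $d\gamma_0$. So, for a suitable orientation of $J$, the class of $d\gamma_0$ is Poincar\'e dual to $[J]\in H_k(U)$. Orient $K$ so that $[K]=q[J]$.

Integration over $K$ is a closed current. By the area formula, it can be written as the $2$-form with measure coefficients $\nu\,d\Vol_k|_K$, where $\nu(y)$ is the oriented area form of the normal plane at almost every $y\in K$. Let $\psi\ge0$ be a smooth function on $\R^n$ with integral $1$, supported in a sufficiently small ball around the origin. Put
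$$\omega(x)=\frac1q\int_K\psi(x-y)\,\nu(y)\,d\Vol_k(y).$$
This is a smooth closed $2$-form with compact support in $U$. It is an average of small translates of the current $K/q$, so it is Poincar\'e dual to $[J]$. For every ball,
\begin{equation}\label{eq:omega}
\int_{B(a,r)}|\omega|\ \le\ \frac1q\int_{\R^n}\psi(w)\Vol_k\big(K\cap B(a-w,r)\big)\,dw\ \le\ \frac{\convol(K)}q\,r^{n-2}.
\end{equation}

The forms $\omega$ and $d\gamma_0$ define the same class in $H^2_c(U;\R)$. Thus $\omega=d\gamma_0+d\beta$ for a $1$-form $\beta$ with compact support in $U$. The form $\gamma=\gamma_0+\beta$ is admissible, and $d\gamma=\omega$. Since $\|\Lambda\|\le\pi$, formulas (\ref{eq:slice}) and (\ref{eq:omega}) show that the connection $\nabla^\gamma$ on $E$ satisfies (\ref{eq:morrey}) with $\varepsilon=\pi\convol(K)/q$. Its curvature on the slices vanishes outside the bounded set $U$. By Theorem \ref{thm:bundle} and Step 2, we must have $\varepsilon\ge\varepsilon_n$. This proves (\ref{eq:satellite}) and statement 2.

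\medskip
\noindent{\bf Step 4.} We deduce statements 3 and 4. Below, $c_1$ and the $C_i$ are positive constants depending only on $k$.

Let $\varphi:S^k\to\R^n$ be a bi-Lipschitz embedding. The preimage of a ball of radius $r$ has diameter at most $2r\Lip(\varphi^{-1})$, so its volume is at most $C_1r^k\Lip(\varphi^{-1})^k$. Therefore
$$\convol\big(\varphi(S^k)\big)\le C_1\big(\Lip(\varphi)\Lip(\varphi^{-1})\big)^k,$$
and statement 3 follows from statement 2.

For statement 4, it suffices to show that $D=\convol(K)$ is at most a constant times $\delta(K)^3$ for every knot $K$. After rescaling, some unit ball contains a part of $K$ of volume at least $D/2$. Cover this ball by at most $17^n$ balls of radius $1/8$. One of them, $B(b,1/8)$, contains a part of $K$ of volume at least $c_1D$. For $1/8<t<1/4$, the set $\Omega_t=K\cap B(b,t)$ satisfies
$$c_1D\ \le\ \Vol_k\Omega_t\ \le\ D/4\ \le\ \tfrac12\Vol_kK .$$
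By Sard's theorem and the coarea formula, we can choose $t$ so that $\partial\Omega_t$ is smooth and has $(k-1)$-volume at most $2D$. This boundary is nonempty, since $K$ is connected.

We apply the deformation theorem for chains modulo two \cite{F} to the cycle $\partial\Omega_t$ and a cubical grid of mesh $h\le1$. It gives a cycle $Q$ in the $(k-1)$-skeleton of the grid, within distance $C_2h$ of $\partial\Omega_t$, such that $\partial\Omega_t-Q$ bounds a chain of mass at most $C_2h\Vol_{k-1}(\partial\Omega_t)$. The cycle $Q$ bounds a chain in the $k$-skeleton of a cube of bounded size made of grid cells. Each $k$-cell occurs at most once in a chain modulo two, so this chain has mass at most $C_3h^{k-n}=C_3h^{-2}$. Consequently,
$$c_1D\ \le\ \delta(K)\Fill(\partial\Omega_t)\ \le\ \delta(K)\,\big(2C_2hD+C_3h^{-2}\big).$$
We may assume that $\delta(K)$ is finite and that $c_1\le1\le C_2$. Taking $h=c_1/(4C_2\delta(K))$ gives $D\le C_4\,\delta(K)^3$. This completes the proof of Theorem \ref{thm:main}.\qed

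\begin{remark}
Assertion $(\ref{eq:satellite})$ involves only the homology class of $K$. Thus statements $2$, $3$ and $4$ hold for every satellite with winding number $q$ of every toral knot of dimension $k\ge2$. In particular, they hold for the connected sum of $K_q$ with an arbitrary knot.
\end{remark}

\begin{remark}
The entropy of Colding and Minicozzi \cite{CM} is
$$\lambda(K)=\sup_{a\in\R^n,\ t>0}\ (4\pi t)^{-k/2}\int_K e^{-|x-a|^2/4t}\,d\Vol_k(x).$$
Taking $t=r^2/4$ gives $\lambda(K)\ge e^{-1}\pi^{-k/2}\convol(K)$. The conformal volume of Li and Yau \cite{LY} is the supremum of the spherical volumes of the M\"obius images of $K$. It is at least $\convol(K)$, since the spherical metric $2|dx|/(1+|x|^2)$ dominates the Euclidean metric on the unit ball. Hence both invariants are bounded below by a constant times $q$ on the whole knot type of $K_q$.
\end{remark}

\end{document}
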